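# Varadhan's formula for supercritical incompressible drifts: sharp thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Varadhan's formula $4t\log\Gamma_t(x,y)\to-|x-y|^2$ for the heat kernel of $\Delta+u\cdot\nabla$ on $\mathbb R^d$, where $d\ge2$ and $\operatorname{div}u=0$. Feng and Zhao proved it for steady (time-independent) drifts in the critical space $L^{d,\infty}$. We prove it for all steady drifts in $L^{d-1}_{\rm loc}$, and show that for $d\ge3$ it can fail in $L^{d-1,\infty}$. We determine exactly which spaces $L^q_tL^p_x$ guarantee the formula, and deduce it for every Leray–Hopf solution of the three-dimensional Navier–Stokes equations. For steady bounded stream matrices, we show that a compact singular set is removable if and only if it is purely 1-unrectifiable. The main new tool is that, for incompressible drifts, the sharp upper bound implies the sharp lower bound.

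## 1. Introduction

### 1.1 Previous results

Let $\Gamma_{s,t}(x,y)$ be the transition density of $dX_t=u(t,X_t)\,dt+\sqrt2\,dW_t$. We study the formula
$$\lim_{t\downarrow0}4t\log\Gamma_{0,t}(x,y)=-|x-y|^2. \tag{1}$$
For regular coefficients it is due to Varadhan [V]. Norris [N] treated rough symmetric operators, and Chen, Fang and Zhang [CFZ] treated Kato-class drifts. Hino and Matsuura [HM] proved an integrated version for drifts in $L^d+L^\infty$.

The strongest results we know for divergence-free drifts are those of Feng and Zhao [FZ]. Their Corollary 1.5 proves (1) under two hypotheses:

1. $u\in L^\infty_t\mathrm{BMO}^{-1}_x$;
2. $u$ is the sum of a field dominated by a fixed $F\in L^{d,\infty}(\mathbb R^d)$, an arbitrarily small field in $L^\infty_t\mathrm{BMO}^{-1}_x$, and a field in $L^1_tL^\infty_x$.

This covers steady $L^{d,\infty}$ drifts. In $L^q_tL^p_x$ with $p>d$, their upper estimate applies when $1/q+d/p\le1$, but their lower estimate is obtained only when $2/q+d/p\le1$. They also give a time-dependent counterexample in $L^\infty_tL^d_x$.

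For supercritical drifts there are heat kernel bounds by Qian and Xi [QX2] and by Albritton and Dong [AD]. These bounds are in general not Gaussian, and they do not identify the limit (1).

### 1.2 Setting

We do not assume uniqueness for supercritical drifts. Instead we prove (1) uniformly over all regularizations.

A *smooth drift* is a divergence-free $w\in C_b^\infty(\mathbb R\times\mathbb R^d;\mathbb R^d)$. Drifts given on a time interval are extended by zero. A *regularization* of $u$ is a sequence of smooth drifts $u_n$ such that
$$\limsup_{n\to\infty}\|u_n-\eta_n*u\|_{L^\infty(\mathbb R\times B)}<\infty\quad\text{for every ball }B,$$
where $\eta_n\geq0$ are space-time mollifiers whose supports shrink to the origin. Write $\Gamma^n$ for the kernel of $u_n$.

**Definition.** The drift $u$ has *property* (V) if, for every regularization and every $L$,
$$\lim_{h\downarrow0}\ \sup_{n}\ \sup_{s\in\mathbb R}\ \sup_{|x|,|y|\le L}\Big|4h\log\Gamma^n_{s,s+h}(x,y)+|x-y|^2\Big|=0.$$

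These two-sided bounds pass to the density of every weak limit point of the measures $\Gamma^n_{s,s+h}(x,y)\,dy$. For $u\in L^\infty_t\mathrm{BMO}^{-1}_x$, they give (1) locally uniformly for the continuous kernel used in [FZ]; see (F2) below.

We write $(\operatorname{div}A)_j=\sum_i\partial_iA_{ij}$. For a ball $B$, let $[A]_B$ be the supremum of the mean oscillation of $A$ over balls contained in $B$. For $A\in L^\infty_t\mathrm{BMO}_x$, normalized to have mean zero on the unit ball, define the closed set
$$S_\sigma(A)=\{z:\ \operatorname{ess\,sup}_t\,[A(t)]_{B_r(z)}\ge\sigma\ \text{ for all }r>0\}.$$
A set is *purely 1-unrectifiable* if it meets every Lipschitz curve in an $\mathcal H^1$-null set.

### 1.3 New results

**Theorem 1.** *Let $d\ge2$ and $\operatorname{div}u=0$. Suppose that for every ball $B$ and every $\sigma>0$ one can write*
$$u=v+a+b+\operatorname{div}A\qquad\text{on }\mathbb R\times B,$$
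*where*

- (H1) $|v(t,x)|\le F(x)$, *with* $F\in L^1(\mathbb R^d)$ *and* $|\{F>\lambda\}|=o(\lambda^{1-d})$ *as* $\lambda\to\infty$;
- (H2) $\|a\|_{L^\infty_tL^d_x}\le\sigma$;
- (H3) $\sup_s\int_s^{s+h}\|b(t)\|_\infty\,dt\to0$ *as* $h\downarrow0$;
- (H4) $A\in L^\infty_t\mathrm{BMO}_x$ *is skew-symmetric and* $S_\sigma(A)$ *is purely 1-unrectifiable.*

*Then $u$ has property* (V).

This contains [FZ, Corollary 1.5]. Their first hypothesis is removed. In their second, the envelope exponent drops from $d$ to $d-1$, the BMO part may be large on a purely unrectifiable set, and the decomposition need only hold locally.

The lower bound comes from the following principle, which involves no norm of the drift.

**Theorem 2.** *Let $(u_n)$ be any sequence of smooth drifts. Suppose that for all $L,R>0$,*
$$\limsup_{h\downarrow0}\ \sup_{n,\,s,\,|x|\le L}4h\log\int_{|z-x|\ge R}\big(\Gamma^n_{s,s+h}(x,z)+\Gamma^n_{s,s+h}(z,x)\big)\,dz\le-R^2. \tag{2}$$
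*Then $4h\log\Gamma^n_{s,s+h}(x,y)\to-|x-y|^2$, uniformly in $n,s$ and locally uniformly in $x,y$.*

The next theorem shows that (H4), and (H1) for $d\ge3$, are sharp. It also shows that the limit in (1) need not exist, even for a steady bounded stream matrix. For steady drifts we write $\Gamma_t=\Gamma_{0,t}$.

**Theorem 3.** *Let $K\subset\mathbb R^d$ be compact and not purely 1-unrectifiable, and let $\varepsilon>0$. There are a bounded, compactly supported, steady, skew-symmetric $U$, smooth outside $K$, and points $x\ne y$, such that the kernel of $u=\operatorname{div}U$ satisfies*
$$\limsup_{t\downarrow0}4t\log\Gamma_t(x,y)\ge-\varepsilon|x-y|^2,\qquad\liminf_{t\downarrow0}4t\log\Gamma_t(x,y)\le-|x-y|^2.$$
*If $d\ge3$, then moreover $u\in L^{d-1,\infty}(\mathbb R^d)$.*

**Corollary 4.** *Let $p,q\in[1,\infty]$. All drifts below are divergence-free, and the time-dependent ones are given on a bounded interval $(0,T)$.*

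**(a)** *Every steady drift in $L^p_{\rm loc}$ has* (V) *if and only if $p\ge d-1$. For $d\ge3$, the condition $|\{|u|>\lambda\}|=o(\lambda^{1-d})$ is sufficient, and $O(\lambda^{1-d})$ is not.*

**(b)** *Every drift in $L^q_tL^p_x$ has* (V) *if and only if $1/q+d/p\le1$ and $(p,q)\neq(d,\infty)$.*

**(c)** *For $p\le q$, every drift in $L^p_xL^q_t$ has* (V) *if and only if $2/q+(d-1)/p\le1$.*

**(d)** *Every Leray–Hopf solution of the unforced Navier–Stokes equations on $\mathbb R^3$ has* (V).

**(e)** *Let $K$ be compact. Then $\operatorname{div}U$ has* (V) *for every steady skew-symmetric $U\in\mathrm{BMO}$ that is continuous outside $K$ if and only if $K$ is purely 1-unrectifiable. The same holds with $L^\infty$ in place of* BMO.

Thus the formula holds for every locally integrable steady flow in the plane, and for every steady flow of locally finite energy in $\mathbb R^3$. In (d) the convergence is uniform in the starting time, including any singular times. In (b) and (d) the new part is the lower bound.

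### 1.4 Quoted results and credit

We use three known facts.

**(F1)** (Hess-Childs, Raquépas and Rowan [HRR], main theorem with Dirac initial data.) For a smooth drift and a Borel set $E$ with $|E|=|B_\varrho|$,
$$\int_E\Gamma_{s,s+h}(x,z)\,dz\le\int_{B_\varrho}(4\pi h)^{-d/2}e^{-|z|^2/4h}\,dz.$$
In particular $\Gamma_{s,s+h}\le h^{-d/2}$. The same inequality holds for $\Gamma_{s,s+h}(\cdot,x)$, which is a transition density for the drift $-u(-t,\cdot)$.

**(F2)** ([QX1]; [FZ, Theorem B.1].) For skew-symmetric $U\in L^\infty_t\mathrm{BMO}_x$, the drift $\operatorname{div}U$ has a continuous kernel. It satisfies two-sided Gaussian bounds whose constants depend only on $d$ and the norm of $U$. If skew-symmetric $U_n\in C_b^\infty$ are bounded in $L^\infty_t\mathrm{BMO}_x$ and converge to $U$ in $L^2_{\rm loc}$, then their kernels converge pointwise to that of $U$. The approximations built in [FZ, Appendix B] form a regularization in our sense.

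**(F3)** (The div–curl estimate [CLMS], with extension of BMO functions from a ball [J].) For a ball $B$, a smooth skew-symmetric $A$, and $f,g\in H^1_0(B)$,
$$\Big|\int A\nabla f\cdot\nabla g\Big|\le C_d[A]_B\|\nabla f\|_2\|\nabla g\|_2.$$

Our upper bound uses Davies's exponential weights [D], together with the idea of [FZ] of making the weight flat on an exceptional set. Here that set depends on the time scale. Nearly flat Lipschitz functions on purely unrectifiable sets are a known tool in geometric measure theory; see [B, AGPP]. Section 4 replaces the moving balls of [FZ] by steady tubes, and uses logarithmic averages as in [N].

## 2. Proof of Theorem 2

Fix $L$ and drop the index $n$. The tails in (2) are monotone in $R$, so we may apply (2) on finer and finer finite grids of radii. This gives a nondecreasing $\epsilon(h)\ge0$, tending to $0$ as $h\downarrow0$, such that
$$\int_{|z-x|\ge R}k(z)\,dz\le e^{-(R^2-\epsilon(h))/4h}\qquad(|x|\le L,\ 0\le R\le2L+1) \tag{3}$$
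for all $n$ and $s$. Here $k$ is either $\Gamma_{s,s+h}(x,\cdot)$ or $\Gamma_{s,s+h}(\cdot,x)$. Let $|x|,|y|\le L$ and $D=|x-y|$.

**Lower bound.** Put
$$E=\{z\in B_R(x):k(z)\ge e^{-R^2/4h}\},$$
and define $\varrho\le R$ by $|E|=|B_\varrho|$. The Gaussian in (F1) gives mass at least $e^{-\varrho^2/4h}$ to the complement of $B_\varrho$, as one sees from its first two coordinates. By (F1) and (3),
$$e^{-\varrho^2/4h}\le\int_{E^c}k\le|B_R|\,e^{-R^2/4h}+e^{-(R^2-\epsilon(h))/4h}.$$
Hence $\varrho^2\ge R^2-\epsilon(h)-4h\log(1+|B_R|)$. It follows that
$$|B_R(x)\setminus E|\to0\quad\text{as }h\downarrow0, \tag{4}$$
uniformly in all the parameters.

Fix $\delta\in(0,1)$ and take $R=D/2+\delta$. The ball $B_\delta(\frac{x+y}2)$ lies in $B_R(x)\cap B_R(y)$. By (4), for small $h$, both $\Gamma_{s,s+h}(x,z)$ and $\Gamma_{s+h,s+2h}(z,y)$ are at least $e^{-R^2/4h}$ on a common subset filling half of this ball. The Chapman–Kolmogorov equation gives
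$$\Gamma_{s,s+2h}(x,y)\ge\tfrac12|B_\delta|\exp\Big(-\frac{(D+2\delta)^2}{4\cdot2h}\Big).$$
Let $h\downarrow0$ and then $\delta\downarrow0$.

**Upper bound.** Fix $\tau\in(0,1)$ and put $h_1=(1-\tau^2)h$, $h_2=\tau^2h$. Every $z$ satisfies $|z-x|\ge(1-\tau)D$ or $|z-y|\ge\tau D$. By Chapman–Kolmogorov, (F1) and (3),
$$\Gamma_{s,s+h}(x,y)\le h_2^{-d/2}e^{-((1-\tau)^2D^2-\epsilon(h))/4h_1}+h_1^{-d/2}e^{-(\tau^2D^2-\epsilon(h))/4h_2}.$$
So $4h\log\Gamma_{s,s+h}(x,y)\le-\frac{1-\tau}{1+\tau}D^2+o(1)$, uniformly. Let $\tau\downarrow0$. ∎

## 3. Proof of Theorem 1

We verify (2). In this section $C$ and $C_0$ depend only on $d$, and $m$ ranges over $\{1,2,4,8,\dots\}$.

### 3.1 Two lemmas

**Lemma 5.** *Let $F$ satisfy* (H1) *and let $\sigma>0$. There is $\alpha_0$ with the following property. Let $\alpha\ge\alpha_0$, and let $G$ be the convolution of $F$ with any probability density. Then there are countably many cubes, with diameters summing to at most $\sigma$, whose union $O$ satisfies*
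$$m\alpha\int_{O^c}G\varphi^2\le C\sigma\big(\|\nabla\varphi\|_2^2+m^4\alpha^2\|\varphi\|_2^2\big)\qquad\text{for all }m\text{ and all }\varphi\in C_c^\infty.$$

*Proof.* Put
$$\omega(\lambda)=\sup_{\lambda'\ge\lambda}(\lambda')^{d-2}\int(F-\lambda')_+.$$
Then $\omega(\lambda)\to0$ as $\lambda\to\infty$. For $d=2$ this is dominated convergence. For $d\ge3$ it follows from $\int(F-\lambda)_+=\int_\lambda^\infty|\{F>\xi\}|\,d\xi$. By Jensen's inequality, $\int(G-\lambda)_+\le\int(F-\lambda)_+$.

For $k\ge0$, let $\mathcal D_k$ be nested grids of cubes of side $\ell_k=2^{-k}/\alpha$, and put $\lambda_k=\sigma\alpha2^{3k/2}$. Call $Q\in\mathcal D_k$ *bad* if $\int_QG>2\lambda_k|Q|$. A bad cube satisfies $\int_Q(G-\lambda_k)_+\ge\lambda_k|Q|$. So the number $N_k$ of bad cubes in $\mathcal D_k$ satisfies $N_k\ell_k^d\lambda_k\le\omega(\sigma\alpha)\lambda_k^{2-d}$, that is,
$$N_k\ell_k\le\omega(\sigma\alpha)\,(\sigma2^{k/2})^{1-d}.$$
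The diameters of all bad cubes therefore sum to at most $C\sigma^{1-d}\omega(\sigma\alpha)$. This is at most $\sigma$ for large $\alpha$.

Let $O$ be the union of the bad cubes, and let $\mu=G\mathbf 1_{O^c}\,dx$. Then $\mu(Q)\le2\lambda_k|Q|$ for every $Q\in\mathcal D_k$. Let $E_k$ denote averaging over the cubes of $\mathcal D_k$. Then
$$\|E_j\varphi\|_{L^2(\mu)}\le(2\lambda_j)^{1/2}\|\varphi\|_2,$$
and Poincaré's inequality gives
$$\|E_{k+1}\varphi-E_k\varphi\|_{L^2(\mu)}\le C\lambda_k^{1/2}\ell_k\|\nabla\varphi\|_2=C(\sigma/\alpha)^{1/2}2^{-k/4}\|\nabla\varphi\|_2.$$
Since $E_k\varphi\to\varphi$ uniformly, summing over $k\ge j$ yields
$$\int\varphi^2\,d\mu\le C\sigma\big(\alpha2^{3j/2}\|\varphi\|_2^2+\alpha^{-1}2^{-j/2}\|\nabla\varphi\|_2^2\big).$$
Take $2^j=m^2$. ∎

**Lemma 6.** *Let $S$ be compact and purely 1-unrectifiable, and let $0<\theta\le1$. Let $g_\rho=\theta$ on $\{\operatorname{dist}(\cdot,S)<2\rho\}$ and $g_\rho=1$ elsewhere. Let $d_\rho(x,z)$ be the infimum of $\int_\gamma g_\rho\,ds$ over Lipschitz curves from $x$ to $z$. Then $d_\rho(x,z)\to|x-z|$ locally uniformly as $\rho\downarrow0$.*

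*Proof.* We have $d_\rho(x,z)\le|x-z|$, so $d_\rho$ is 1-Lipschitz in each variable. Pointwise convergence therefore suffices.

Let $\rho_j\downarrow0$, and take constant-speed curves $\gamma_j$ on $[0,1]$ that minimize up to $1/j$. Their speeds are at most $(|x-z|+1)/\theta$. Along a subsequence, $\gamma_j\to\gamma$ uniformly and $\dot\gamma_j\to\dot\gamma$ weakly-$*$, with $\gamma$ Lipschitz.

If $I\subset\gamma^{-1}(S^c)$ is compact, then $g_{\rho_j}(\gamma_j)=1$ on $I$ for large $j$. Hence $\liminf_jd_{\rho_j}(x,z)\ge\int_I|\dot\gamma|$. By the area formula and pure unrectifiability, $\int_{\gamma^{-1}(S)}|\dot\gamma|=0$. Exhausting $\gamma^{-1}(S^c)$ by compact sets gives
$$\liminf_jd_{\rho_j}(x,z)\ge\int_0^1|\dot\gamma|\ge|x-z|.\qquad∎$$

### 3.2 The weight

A smooth divergence-free field $w$ equals $\operatorname{div}U$ for the skew-symmetric matrix
$$U_{ij}(t,z)=\int_0^1\lambda^{d-2}\big(z_iw_j(t,\lambda z)-z_jw_i(t,\lambda z)\big)\,d\lambda.$$
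Multiplying $U$ by a spatial cutoff truncates $w$ and keeps it divergence-free. Applied to $\eta_n*u$, this shows that regularizations exist.

Fix a regularization $(u_n)$ and $L\ge1$. Let $w_n$ be smooth drifts that equal $u_n$ on $\mathbb R\times B_{5L}$ and vanish outside $\mathbb R\times B_{6L}$. We need no uniform bound on $w_n$ in between.

**Proposition 7.** *Let $0<R\le L$ and $0<\sigma<\min(1,R/2)$. There are $\alpha_0$ and functions $\beta_n\ge0$, with $\sup_{n,s}\int_s^{s+h}\beta_n\to0$ as $h\downarrow0$, such that the following holds. For every $n$, $\alpha\ge\alpha_0$ and $|x|\le2L$, there is a bounded 1-Lipschitz $\psi$ with*
$$\psi(x)=0,\qquad\psi\ge R-2\sigma\ \text{ outside }B_R(x),$$
*and, for all $t$, $m$ and $\varphi\in H^1$,*
$$m\alpha\Big|\int w_n(t)\cdot\nabla\psi\,\varphi^2\Big|\le C_0\sigma\big(\|\nabla\varphi\|_2^2+m^4\alpha^2\|\varphi\|_2^2\big)+m\alpha\beta_n(t)\|\varphi\|_2^2. \tag{5}$$

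*Proof.* **Step 1: parameters.** Take the decomposition of $u$ for $B_{5L}$ and $\sigma$. Put
$$S=S_\sigma(A)\cap\overline{B_{4L}},\qquad\theta=\sigma/(1+\|A\|_{L^\infty_t\mathrm{BMO}_x}).$$
By Lemma 6, choose $\rho\le1$ such that $d_\rho(x,z)\ge|x-z|-\sigma$ for $x,z\in\overline{B_{3L}}$.

The compact set $Y=\{z\in\overline{B_{4L}}:\operatorname{dist}(z,S)\ge\rho\}$ misses $S_\sigma(A)$. So there is $\ell_*\le\rho$ such that $\operatorname{ess\,sup}_t[A(t)]_{B_{2\ell_*}(z)}\le\sigma$ for all $z\in Y$.

For large $n$, we have on $\mathbb R\times B_{4L}$
$$w_n=v_n+a_n+b_n+\operatorname{div}A_n.$$
Here $v_n,a_n,A_n$ are the convolutions of $v,a,A$ with $\eta_n$, and $b_n$ is $\eta_n*b$ plus a uniformly bounded field. For large $n$ these terms have the following properties.

- $|v_n|\le G_n$, where $G_n$ is the convolution of $F$ with a probability density.
- $\|a_n(t)\|_d\le\sigma$.
- $\beta_n(t):=\|b_n(t)\|_\infty$ has the required uniform integrability.
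- $\|A_n(t)\|_{\rm BMO}\le\|A\|_{L^\infty_t\mathrm{BMO}_x}$, and $[A_n(t)]_{B_{\ell_*}(z)}\le\sigma$ for $z\in Y$.

For the finitely many remaining $n$, take $\beta_n=\|w_n\|_\infty$ and $\psi=\min(|\cdot-x|,R)$. From now on $n$ is large. Take $\alpha_0\ge1/\ell_*$ as in Lemma 5.

**Step 2: construction.** Let $\psi_0=\min(d_\rho(x,\cdot),R-\sigma)$. This function is 1-Lipschitz, and $|\nabla\psi_0|\le\theta$ where $\operatorname{dist}(\cdot,S)<2\rho$. It equals $R-\sigma$ outside $B_R(x)$, because every curve from $x$ to such a point meets $\partial B_R(x)$.

Let $Q_i$ be the cubes of Lemma 5 for $G_n$ and $\alpha$, with union $O$. The set $Z=\bigcup_i\psi_0(Q_i)$ is a union of intervals, and $|Z|\le\sigma$. Define
$$\psi(z)=\big|[0,\psi_0(z)]\setminus Z\big|.$$
Then $\psi(x)=0$, $|\nabla\psi|\le|\nabla\psi_0|$ almost everywhere, and $\psi$ is constant on each $Q_i$. Outside $B_R(x)$ it is a constant at least $R-2\sigma$. Moreover,
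$$[A_n(t)]_B\,\|\nabla\psi\|_{L^\infty(B)}\le\sigma\quad\text{for every ball }B=B_\ell(z)\text{ with }\ell\le\ell_*. \tag{6}$$
Indeed, if $z\in Y$, the first factor is at most $\sigma$. If $\operatorname{dist}(z,S)<\rho$, the second factor is at most $\theta$. If $|z|>4L$, the second factor vanishes.

**Step 3: proof of (5).** By density, assume $\varphi\in C_c^\infty$. The term $b_n$ contributes at most $m\alpha\beta_n\|\varphi\|_2^2$. The term $v_n$ is controlled by Lemma 5, since $\nabla\psi=0$ almost everywhere on $O$. For $a_n$, Sobolev's inequality gives
$$\int|a_n|\varphi^2\le\sigma\|\varphi^2\|_{d/(d-1)}\le C\sigma\|\varphi\|_2\|\nabla\varphi\|_2,$$
and Young's inequality gives the required bound.

For $A_n$ we localize as in [FZ, Lemma 2.1]. Let $\ell=1/(m\alpha)\le\ell_*$. Take smooth $\chi_k$, supported in balls $B_\ell(z_k)$, with $\sum\chi_k^2=1$ and $\sum|\nabla\chi_k|^2\le C\ell^{-2}$. Put $\varphi_k=\chi_k\varphi$. By skew symmetry,
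$$\int\operatorname{div}A_n\cdot\nabla\psi\,\varphi_k^2=-2\int A_n\nabla\big((\psi-\psi(z_k))\varphi_k\big)\cdot\nabla\varphi_k.$$
By (F3) and (6), the absolute value of this is at most
$$C\sigma\big(\|\varphi_k\|_2+\ell\|\nabla\varphi_k\|_2\big)\|\nabla\varphi_k\|_2.$$
The sum over $k$ is at most $C\sigma(\ell\|\nabla\varphi\|_2^2+\ell^{-1}\|\varphi\|_2^2)$. Multiplying by $m\alpha=1/\ell$ completes the proof. ∎

### 3.3 The tail bound for $w_n$

Let $\widetilde{\mathbb P}^n_{s,x}$ be the law of the diffusion with drift $w_n$. We claim that for $0<R\le L$,
$$\limsup_{h\downarrow0}\ \sup_{n,\,s,\,|x|\le2L}4h\log\widetilde{\mathbb P}^n_{s,x}(|X_{s+h}-x|\ge R)\le-R^2. \tag{7}$$
Take $\sigma$ as in Proposition 7 with $C_0\sigma\le1$. For small $h$, put $\alpha=R/(2h)$ and let $\psi$ be the corresponding weight. For a time interval $I$, let $P_I$ be the transition operator of $w_n$, and put $P^\kappa_I=e^{-\kappa\psi}P_Ie^{\kappa\psi}$.

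**The $L^2$ bound.** Since $\operatorname{div}w_n=0$, the function $\varphi(t)=P^\kappa_{[t,t']}f$ satisfies
$$-\frac12\frac d{dt}\|\varphi\|_2^2=-\|\nabla\varphi\|_2^2+\kappa^2\int|\nabla\psi|^2\varphi^2+\kappa\int w_n\cdot\nabla\psi\,\varphi^2.$$
With $\kappa=m\alpha$, (5) and Gronwall's lemma give
$$\|P^{m\alpha}_I\|_{2\to2}\le\exp\Big((1+C_0\sigma)m^4\alpha^2|I|+m\alpha\int_I\beta_n\Big). \tag{8}$$

**Smoothing.** Let $f\ge0$ and $m\ge2$. Write $f=f^{1/2}f^{1/2}$ and apply Hölder's inequality for the transition probability, with exponents $m$ and $2m$. This gives
$$P^\alpha_If\le\big(P_I^{m\alpha}(f^{m/2})\big)^{1/m}\big(P_I(f^m)\big)^{1/(2m)}.$$
By (F1), $P_I(f^m)\le|I|^{-d/2}\|f\|_m^m$. Combining this with (8),
$$\|P^\alpha_If\|_{2m}\le|I|^{-d/(4m)}\exp\Big(2m^3\alpha^2|I|+\alpha\int_I\beta_n\Big)\|f\|_m. \tag{9}$$

Put $s_k=s+16^{-k}h^2$. Use (8) with $m=1$ on $[s_0,s+h]$. Then use (9) with $m=2^k$ on $I_k=[s_k,s_{k-1}]$, for $k=1,2,\dots$. We have
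$$\sum_{k\ge1}8^k|I_k|=15h^2,\qquad\prod_{k\ge1}|I_k|^{-d/2^{k+2}}\le Ch^{-d/2}.$$
Hence, for every $k$,
$$\|P^\alpha_{[s_k,s+h]}f\|_{2^{k+1}}\le Ch^{-d/2}\exp\Big((1+C_0\sigma)\alpha^2h+30\alpha^2h^2+\alpha\int_s^{s+h}\beta_n\Big)\|f\|_2.$$

Take $f=\mathbf 1_{B_N(x)}$, with $N$ fixed. The functions on the left converge locally uniformly to the continuous function $P^\alpha_{[s,s+h]}f$. That function is therefore bounded everywhere by the right side. By the properties of $\psi$,
$$\widetilde{\mathbb P}^n_{s,x}(R\le|X_{s+h}-x|<N)\le e^{-\alpha(R-2\sigma)}P^\alpha_{[s,s+h]}f(x).$$
Thus $4h$ times the logarithm of this probability is at most
$$-2R(R-2\sigma)+(1+C_0\sigma)R^2+o(1),$$
uniformly in $n,s,x$.

**Large distances.** Suppose $|X_{s+h}-x|\ge N>8L$. After the last visit of $X$ to $\overline{B_{6L}}$ the drift vanishes. So $\sqrt2W$ has an increment of size at least $N-8L$ within $[s,s+h]$. This has probability at most $Ce^{-(N-8L)^2/(Ch)}$, which is at most $Ce^{-R^2/4h}$ for a suitable fixed $N$. Letting $\sigma\downarrow0$ proves (7).

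### 3.4 Removing the truncation

Let $|x|\le L$ and $0<\delta<R\le L$. Let $\tau$ be the exit time from $B_R(x)$. It has the same law for the drifts $u_n$ and $w_n$.

By (7) with radius $\delta$, for small $h$ we have
$$\widetilde{\mathbb P}^n_{s',z}(|X_{s'+h'}-z|<\delta)\ge\tfrac12\qquad\text{for all }n,\ s',\ |z|\le2L,\ 0\le h'\le h.$$
The strong Markov property at $\tau$ then gives
$$\int_{|z-x|\ge R}\Gamma^n_{s,s+h}(x,z)\,dz\le\widetilde{\mathbb P}^n_{s,x}(\tau\le s+h)\le2\,\widetilde{\mathbb P}^n_{s,x}(|X_{s+h}-x|\ge R-\delta).$$
Apply (7) and let $\delta\downarrow0$. Since $L$ is arbitrary, this bounds the first term in (2).

The hypotheses of Theorem 1 are invariant under $u\mapsto-u(-t,\cdot)$, so the same argument bounds the second term. Theorem 2 now gives (V). ∎

## 4. Proof of Theorem 3

Let $M\ge2$, to be fixed in terms of $d$ and $\varepsilon$. Matrices carry the operator norm, and $C$ depends only on $d$.

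**Step 1: polygons near $K$.** Up to an $\mathcal H^1$-null set, a Lipschitz curve is covered by countably many $C^1$ arcs [M, Theorem 15.21]. So, after a rotation, there is a graph $G(\xi)=(\xi,f(\xi))$, with $f$ 1-Lipschitz, such that $E=G^{-1}(K)\subset\mathbb R$ has positive measure.

By the density theorem, choose a compact interval $J$ with $|J\setminus E|<M^{-2}|J|$. Let $x,y$ be the images of its endpoints, and let $D=|x-y|\ge|J|$.

Divide $J$ into $n$ equal intervals, and let $\Pi_n$ be the corresponding inscribed polygon from $x$ to $y$. Its length $\mathcal L$ lies in $[D,2D]$. Discard the edges over intervals that miss $E$, and shorten the other edges slightly. We obtain pairwise disjoint closed segments $\Sigma_i\subset\Pi_n$. They lie within distance $2D/n$ of $K$, and they cover all of $\Pi_n$ except a part of length at most $2M^{-2}\mathcal L$.

**Step 2: inserting tubes.** Let $U_{n-1}\in C_c^\infty$ be skew-symmetric with $|U_{n-1}|\le2M$. Let $e_i$ be the forward unit tangent of $\Sigma_i$. Choose a unit vector $\nu_i\perp e_i$ and a point $z_i\in\Sigma_i$. For small $r>0$ put
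$$Z_i(z)=\frac Mr\,\big(\nu_i\cdot(z-z_i)\big)\,(\nu_i\otimes e_i-e_i\otimes\nu_i),\qquad\text{so that}\quad\operatorname{div}Z_i=\frac Mre_i.$$
Take smooth cutoffs $0\le\chi_i\le1$, equal to $1$ on the $r$-neighbourhood of $\Sigma_i$ and supported in its $2r$-neighbourhood, with $|\nabla\chi_i|\le C/r$. Their supports are disjoint for small $r$. Define
$$U^r=\Big(1-\sum_i\chi_i\Big)U_{n-1}+\sum_i\chi_iZ_i,\qquad u^r=\operatorname{div}U^r,\qquad T^r=\bigcup_i\operatorname{supp}\chi_i.$$
For all sufficiently small $r$,
$$|U^r|\le2M,\qquad|\nabla U^r|\le CM/r,\qquad|T^r|\le CDr^{d-1}. \tag{10}$$

**Step 3: the cost of following the tubes.** Let $\Gamma^r$ be the kernel of $u^r$. Let $\gamma:[0,\tau]\to\Pi_n$ run from $x$ to $y$ at speed $M/r$, so that $\tau=\mathcal Lr/M$. Fix $\phi\in C_c^\infty(B_1)$ with $\|\phi\|_2=1$. For $0\le s\le\tau$ put
$$\phi_s(z)=r^{-d/2}\phi\big((z-\gamma(s))/r\big),\qquad g(s,z)=\log\Gamma^r_{\tau+r^2-s}(z,y).$$
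Then $-\partial_sg=\Delta g+|\nabla g|^2+u^r\cdot\nabla g$. Hence
$$\begin{aligned}\frac d{ds}\int g\phi_s^2&=\int\Big(2\phi_s\nabla\phi_s\cdot\nabla g+(\dot\gamma-u^r)\cdot\nabla g\,\phi_s^2-|\nabla g|^2\phi_s^2\Big)\\&\le\frac C{r^2}+\frac12\int|\dot\gamma-u^r|^2\phi_s^2.\end{aligned}$$
The last integral vanishes when $\gamma(s)\in\bigcup_i\Sigma_i$. The other times have measure at most $2M^{-2}\tau$, and at those times it is at most $CM^2/r^2$. Therefore
$$\int g(0)\phi_0^2\ge\int g(\tau)\phi_\tau^2-C\tau/r^2.$$

By (F2), there is $c=c(d,M)>0$ such that, for $r\le1$, we have $\Gamma^r_{r^2}(x,\cdot)\ge c\phi_0^2$ everywhere and $\Gamma^r_{r^2}(\cdot,y)\ge c$ on $B_r(y)$. Put $t=\tau+2r^2$. Chapman–Kolmogorov and Jensen's inequality give
$$\log\Gamma^r_t(x,y)\ge\log c+\int g(0)\phi_0^2\ge2\log c-C\tau/r^2.$$
As $r\downarrow0$, we have $t\to0$ and $t/\tau\to1$. Also $\tau/r\le2D/M$. Hence
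$$\liminf_{r\downarrow0}4t\log\Gamma^r_t(x,y)\ge-CD^2/M^2. \tag{11}$$
Fix $M$ so large that the right side exceeds $-\varepsilon D^2$.

**Step 4: iteration.** Start from $U_0=0$. We choose $U_n=U^{r_n}$ and times $t_n,t_n'<1/n$ so that the kernel $\Gamma$ of $U_n$ satisfies, for all $j\le n$,
$$4t_j\log\Gamma_{t_j}(x,y)>-\varepsilon D^2,\qquad4t_j'\log\Gamma_{t_j'}(x,y)<-D^2+1/j. \tag{12}$$
By (10), $U^r\to U_{n-1}$ boundedly and in $L^2$ as $r\downarrow0$. So by (F2), the finitely many strict inequalities with $j<n$ persist for small $r$. By (11), a small $r_n$ also provides $t_n$. We require in addition that $r_n\le r_{n-1}/2$. Since $U_n\in C_c^\infty$, Theorem 1 then provides $t_n'$.

Write $T_n=T^{r_n}$. Then $U_n=U_{n-1}$ outside $T_n$, and $\sum|T_n|<\infty$. So $U_n$ converges in $L^2$ to a skew-symmetric $U$ with $|U|\le2M$. The set $T_n$ lies within distance $2D/n+2r_n$ of $K$. Hence $U$ is compactly supported and smooth outside $K$. By (F2), the inequalities (12) hold in non-strict form for the kernel of $U$ and for all $j$. This proves both limit assertions.

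**Step 5: integrability.** Let $d\ge3$. By (10), $\|\nabla(U_n-U_{n-1})\|_1\le CMDr_n^{d-2}$, which is summable. So $U_n\to U$ in $W^{1,1}$.

Given $\lambda>0$, let $n$ be the first index for which the gradient bound $CM/r_n$ in (10) exceeds $\lambda$. Almost everywhere outside $\bigcup_{j\ge n}T_j$ we have $|\nabla U|=|\nabla U_{n-1}|\le\lambda$. Thus
$$|\{|\nabla U|>\lambda\}|\le CDr_n^{d-1}\le CD\,(M/\lambda)^{d-1},$$
and $u\in L^{d-1,\infty}$. ∎

## 5. Proof of Corollary 4

**(a)** For sufficiency, apply Theorem 1 with $v=u\mathbf 1_B$ and $F=|v|$. For $d\ge3$, Theorem 3 with $K$ a segment gives a compactly supported counterexample in $L^{d-1,\infty}$. It lies in $L^p$ for every $p<d-1$.

**(b), sufficiency.** The hypotheses force $p>d$. If $p=\infty$, take $b=u$. Otherwise put
$$k(t)=\big(\sigma^{-d}\|u(t)\|_p^p\big)^{1/(p-d)},\qquad a=u\mathbf 1_{\{|u|>k\}},\qquad b=u-a.$$
Then $\|a(t)\|_d\le\sigma$ and $\|b(t)\|_\infty\le k(t)$. Also $k\in L^1(0,T)$, because $p/(p-d)\le q$. This splitting does not use $\operatorname{div}u=0$.

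**(c), sufficiency.** Restrict $u$ to a ball, and put $G(x)=\|u(\cdot,x)\|_{L^q_t}$. If $q=\infty$, take $F=G$. Otherwise $q\ge d+1$, and we may lower $p$ until $2/q+(d-1)/p=1$. Put $F=G^{p/(d-1)}\in L^{d-1}$ and $v=u\mathbf 1_{\{|u|\le F\}}$. Then
$$\iint|u-v|^{d+1}\le\int_{\{G>0\}}F^{d+1-q}G^q=\int G^p<\infty.$$
Now split $u-v\in L^{d+1}_{t,x}$ as in (b).

**(b) and (c), necessity.** The drift constructed in [FZ, Theorem 1.3] has a bounded stream matrix and violates (1). By (F2), it does not have (V). It belongs to $L^\infty_tL^d_x$ and has the form
$$\sum_n\delta_n^{-1}\,\Phi\big((x-\gamma_n(t))/\delta_n\big)\,\mathbf 1_{I_n}(t).$$
Here $\Phi\in C_c^\infty$, the lengths $\delta_n=|I_n|$ decay faster than geometrically, and $\gamma_n$ crosses a unit segment at constant speed during $I_n$.

The $n$-th term has norm $O(\delta_n^{1/q+d/p-1})$ in $L^q_tL^p_x$. It is supported in a tube of volume $O(\delta_n^{d-1})$, and at each point it is nonzero for a time $O(\delta_n^2)$. So it has norm $O(\delta_n^{2/q+(d-1)/p-1})$ in $L^p_xL^q_t$. This one drift therefore lies in every excluded space.

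**(d)** Leray–Hopf solutions lie in $L^1(0,T;L^\infty)$, so (b) applies. This fact is classical (see [FGT]), and we recall a proof on $\mathbb R^3$.

Since $\nabla u\in L^2_{t,x}$ and $\dot H^1\subset L^{6,2}$, we have $u\cdot\nabla u\in L^1_tL^{3/2,1}_x$. The Leray projection is bounded on $L^{3/2,1}$. The bound $\|e^{\tau\Delta}\mathbf 1_E\|_\infty\le\min(1,|E|\tau^{-3/2})$ and the layer-cake formula give
$$\int_0^\infty\|e^{\tau\Delta}f\|_\infty\,d\tau\le C\|f\|_{L^{3/2,1}}.$$
Duhamel's formula and $\|e^{t\Delta}u(0)\|_\infty\le Ct^{-3/4}\|u(0)\|_2$ then give $u\in L^1(0,T;L^\infty)$.

**(e)** If $U$ is continuous outside $K$, then $S_\sigma(U)\subset K$ for all $\sigma>0$. So Theorem 1 applies with $A=U$ when $K$ is purely 1-unrectifiable. The converse is Theorem 3. ∎
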